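\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{blank}{}[section]
\newtheorem{proposition}[blank]{Proposition}
\newtheorem{corollary}[blank]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmaprime}{Theorem A$'$}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{dblank}[blank]{}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathbb I}
\newcommand{\rbar}{\overline{\R}}
\newcommand{\rr}{\mathfrak R}
\newcommand{\rhat}{\widehat{\rr}}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Triangulation and tameness in expansions of the real field}
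\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An expansion of the real field fails to define the natural numbers exactly when each of its compact definable sets can be triangulated by a compact family of simplices with totally disconnected vertex set. The spaces that occur are precisely the inverse limits of finite simplicial complexes of bounded dimension under simplicial maps. The triangulations are ambient and uniform in parameters, and they yield topological triviality of definable families.
\end{abstract}

\maketitle

\section{Introduction}

We determine the topology of the compact sets that can be adjoined to the real field $\rbar$ without making the set $\N$ of natural numbers definable. The main result is a triangulation theorem that holds in every expansion of $\rbar$ in which $\N$ is undefinable. It differs from the classical theorem in that the complex is compact rather than finite.

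Little logic is required. An expansion of $\rbar$ (or a structure, for short) may be regarded as a collection of subsets of the spaces $\R^n$, called definable, that includes the semialgebraic sets and is closed under boolean operations, cartesian products and coordinate projections; see~\cite{geocat}. The \textbf{open core} $\rr^\circ$ of a structure $\rr$ is the structure generated by its closed definable sets~\cite{opencore}.

\subsection*{Avoiding the natural numbers}
Call $E\subseteq\R^n$ \textbf{tame} if $(\rbar,E)$ does not define $\N$. Since $(\rbar,\N)$ defines every projective set~\cite[(37.6)]{kechris}, this is the least one can ask if the sets generated by $E$ are to have any geometry. Miller's program~\cite{tameness} proposes that for closed $E$ it should also be enough.

Two theorems bear this out. Suppose that $\rr$ does not define $\N$. Hieronymi and Miller~\cite{HM} proved that topological and Assouad dimension agree on projections of closed definable sets. Hieronymi and Walsberg~\cite{HW} have just proved Miller's conjecture that every set definable in $\rr^\circ$ has interior or is nowhere dense. They do so by decomposing such sets into cells, possibly uncountably many.

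Neither theorem says which spaces occur. Every compact metrizable space has a metric for which the two dimensions agree~\cite{luu}, and a decomposition does not record how the cells are attached to each other. For o-minimal structures the question is settled by triangulation: up to homeomorphism, the compact definable sets are the finite polyhedra. In general one must allow Cantor sets~\cite{fkms} and the topologist's sine curve, so even locally finite complexes are inadequate.

\subsection*{Profinite complexes}
Simplices are closed and linear. The relative interior $\sigma^\circ$ of a simplex $\sigma$ is called an \textbf{open simplex}.

\begin{dblank}\label{complex}
A \textbf{profinite complex} in $\R^n$ is a collection $\K$ of simplices such that:
\begin{enumerate}
\item every face of a member is a member, and distinct members have disjoint relative interiors;
\item the vertex sets of the members form a compact family in the Hausdorff metric;
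\item the set $V(\K)$ of all vertices is totally disconnected.
\end{enumerate}
The \textbf{support} $|\K|$ is the union of the members. A \textbf{profinite polyhedron} is a space homeomorphic to such a support.
\end{dblank}

Condition (2) allows vertices to merge in the limit, but requires that the limit again be the vertex set of a member. The Hawaiian earring, the cone over a Cantor set, the closed topologist's sine curve and the solenoids are all profinite polyhedra.

\subsection*{Standing conventions}
\begin{itemize}
\item $\I=[0,1]$, and $\rr$ is an expansion of $\rbar$.
\item For $Z\subseteq X\times Y$ and $x\in X$, the fiber of $Z$ over $x$ is $Z_x$.
\item A \textbf{partition} of $\R^n$ is a finite partition into sets definable in $\rr^\circ$. Its \textbf{cells} are the connected components of its members.
\item $\rhat$ is the collection of all unions of cells of partitions.
\end{itemize}
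We shall see in~\ref{hat} that if $\rr$ does not define $\N$, then $\rhat$ is a structure that expands $\rr^\circ$ and does not define $\N$ either. If $\rr^\circ$ is o-minimal, then $\rhat=\rr^\circ$.

Here is the main result.

\begin{thma}
Suppose that $\rr$ does not define $\N$. Let $A_1,\dots,A_k\subseteq\R^n$ be bounded and definable in $\rr^\circ$. Then there are a homeomorphism $h$ of $\R^n$ and a profinite complex $\K$ with support $\I^n$ such that each $h(A_i)$ is a union of open simplices of $\K$.

Moreover, $h$ and $\K$ are definable in $\rhat$, and the coordinates of the vertices lie in a nowhere dense subset of $\R$ definable in $\rr^\circ$.
\end{thma}

For $n=1$ this is Miller's conjecture, and for o-minimal $\rr$ it is the usual triangulation theorem. For a single compact set it has a converse, which gives a complete classification.

\begin{thmaprime}
The following are equivalent for a compact metrizable space $X$.
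\begin{enumerate}
\item $X$ is homeomorphic to a tame subset of some $\R^n$.
\item $X$ is a profinite polyhedron.
\item $X$ is homeomorphic to the inverse limit of a sequence of finite simplicial complexes of bounded dimension, with simplicial bonding maps.
\end{enumerate}
\end{thmaprime}

No subdivision is allowed in (3). With piecewise linear bonding maps one would obtain every finite-dimensional compact metrizable space~\cite{freudenthal}. Informally: \emph{avoiding $\N$ has the same topological content as o-minimality, with ``finite'' replaced by ``profinite''.}

Embeddings can be classified as well, and a single structure accounts for all of them.

\begin{thmb}
There are a structure $\mathfrak U$ that does not define $\N$, and compact totally disconnected sets $V_n\subseteq\I^n$, with the following properties.
\begin{enumerate}
\item Every union of open simplices with vertices in $V_n$ is definable in $\mathfrak U$.
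\item For all $\rr$ and $A_1,\dots,A_k$ as in Theorem~A, the first assertion of that theorem holds with $V(\K)\subseteq V_n$.
\end{enumerate}
Thus, a compact $E\subseteq\R^n$ can be carried to a tame set by a homeomorphism of $\R^n$ if and only if it can be so carried to the support of a profinite complex with vertices in $V_n$.
\end{thmb}

We also extend Hardt's triviality theorem~\cite{hardt} to this setting.

\begin{thmc}
Suppose that $\rr$ does not define $\N$. Let $A_1,\dots,A_k\subseteq\R^m\times\R^n$ be definable in $\rr^\circ$. Then there is a partition of $\R^m$ with the following property. For each cell $W$ and each $w_0\in W$, some homeomorphism of $W\times\R^n$, definable in $\rhat$ and commuting with the projection on $W$, carries $W\times(A_i)_{w_0}$ onto $A_i\cap(W\times\R^n)$ for every $i$.
\end{thmc}

Two consequences follow quickly. The first is a topological counterpart to the metric characterization in~\cite{HM}.

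\begin{corollary}
The following are equivalent.
\begin{enumerate}
\item $\rr$ does not define $\N$.
\item Every compact set definable in $\rr$ is a profinite polyhedron.
\item For every compact $E\subseteq\R^m\times\R^n$ definable in $\rr$, the homeomorphism type of $E_w$ is locally constant on a dense open subset of $\R^m$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~A$'$ gives (1)$\Rightarrow$(2). Theorem~C gives (1)$\Rightarrow$(3), because the members of a partition have nowhere dense boundaries.

If $\rr$ defines $\N$, then it defines all compact sets. The pseudo-arc violates (2), since a profinite polyhedron that contains no arc is totally disconnected. The union of $\I\times\{0\}$ with the points $(p/q,1/q)$, for $p/q\in\I$ in lowest terms, violates~(3).
\end{proof}

\begin{corollary}
Suppose that every closed nowhere dense subset of $\R$ definable in $\rr$ is countable. Then the complexes in Theorem~A are countable, and every family of sets definable in $\rr^\circ$ has only countably many homeomorphism types.
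\end{corollary}

\begin{proof}
As no Cantor subset of $\R$ is definable, neither is $\N$. The first claim is immediate. For the second, identify $\R^m$ with an open cube and apply Theorem~A to the members of the partition from Theorem~C. Each cell corresponds to a union of open simplices, so there are countably many cells.
\end{proof}

Two debts should be made explicit.

(i)~The decomposition theorem of~\cite{HW} is our main input. We quote it (\ref{HWfact}) and give no new proof of Miller's conjecture. It was preceded, for d-minimal structures, by work of Farris and Hieronymi~\cite{FH}. The passage to $\rhat$ is in the spirit of the expansions by arbitrary subsets of sparse sets in~\cite{sparse} and by connected components in~\cite{dmst}.

(ii)~Our induction follows the outline of the classical proof~\cite{loj,hironaka} as given by van den Dries~\cite[Chapter~8]{vdd}: choose a good direction, extend the functions that bound the cells, subdivide, and linearize. Deducing triviality from triangulation in families is also classical~\cite[Chapter~9]{vdd}. What has to be added is control of limits, since there are now infinitely many simplices, they may collapse, and they must converge to simplices. We know of no earlier triangulation theorem of this kind, even for $(\rbar,2^\Z)$.

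The paper is organized as follows. Section~\ref{S:prelim} treats $\rhat$. Section~\ref{S:prelude} contains the purely topological part of the argument. In Section~\ref{S:proofs} we prove a version of Theorem~A with parameters (Theorem~D) and derive the results above. Section~\ref{S:conc} has examples and questions.

\section{Preliminaries}\label{S:prelim}

In this section and in Section~\ref{S:proofs}, we assume that $\rr$ does not define $\N$. We quote four results.

\begin{blank}[{\cite[Theorems A and B]{HW}}]\label{HWfact}
\leavevmode
\begin{enumerate}
\item Every subset of $\R$ definable in $\rr^\circ$ has interior or is nowhere dense.
\item Let $A_1,\dots,A_k\subseteq\R^{n+1}$ be definable in $\rr^\circ$. There are partitions $\G$ of $\R^n$ and $\G'$ of $\R^{n+1}$ such that each $A_i$ is a union of members of $\G'$ and, for each $G\in\G'$ and each cell $W$ of $\G$, the set $G\cap(W\times\R)$ is a union of graphs of continuous functions $W\to\R$.
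\end{enumerate}
\end{blank}

(In~\cite{HW}, the line is replaced by $(-1,1)$, and the set in (2) is a union either of graphs or of open bands between two graphs. By taking convex combinations, a band is itself a union of graphs.)

\begin{blank}[{\cite[\S7, Main Lemma]{tameness}}]\label{miller}
If every subset of $\R$ definable in a given structure has interior or is nowhere dense, then the same holds for every definable subset of every $\R^n$.
\end{blank}

\begin{blank}[{\cite[Proposition 5.5]{fhw}, \cite[Theorem B]{tetra}}]\label{select}
Let $A\subseteq\R^m\times\R^N$ be closed and definable in a structure that does not define $\N$. If the projection of $A$ on $\R^m$ has interior, then $A$ contains the graph of a $C^1$ map on an open box.
\end{blank}

(The first reference gives a continuous definable selection on an open set, and the second makes it $C^1$ on a smaller one.)

\begin{blank}[\cite{fkms}]\label{cantor}
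There is a tame Cantor set $K\subseteq\R$.
\end{blank}

We fix such a $K$ with $\min K=0$ and $\max K=1$.

\subsection*{Unions of cells}
We often use that a connected subset of a member of a partition lies in one cell. In particular, each cell of a refinement lies in a cell of the original partition.

\begin{proposition}\label{hat}
\leavevmode
\begin{enumerate}
\item $\rhat$ is a structure that expands $\rr^\circ$.
\item If $A$ is in $\rhat$, then so is every union of components of $A$, and so is the relation of lying in the same component of $A$.
\item A subset of $\R$ in $\rhat$ without interior is contained in a nowhere dense set definable in $\rr^\circ$. Every set in $\rhat$ has interior or is nowhere dense, and $\rhat$ does not define $\N$.
\item Given $A_1,\dots,A_k\subseteq\R^m\times\R^N$ in $\rhat$, there is a partition of $\R^m$ such that, for each cell $W$, every point of $W\times\R^N$ lies on the graph of a continuous map $W\to\R^N$ that is, for each $i$, contained in or disjoint from $A_i$.
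\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (4) for sets definable in $\rr^\circ$, by induction on $N$. The case $N=1$ is~\ref{HWfact}.2. For sets in $\R^m\times\R^N\times\R$, that case gives a partition $\G$ of $\R^{m+N}$. Apply the inductive hypothesis to the members of $\G$, and let $W$ be a cell of the resulting partition of $\R^m$. Given $(w_0,z,y)$ with $w_0\in W$, there is a continuous $s\colon W\to\R^N$ with $s(w_0)=z$ whose graph lies in a member of $\G$, hence in a cell $W'$. Take a suitable $s'\colon W'\to\R$ with $s'(w_0,z)=y$. Then $w\mapsto(s(w),s'(w,s(w)))$ is as required.

If the $A_i$ are unions of cells of partitions, apply this to the members of those partitions. The graphs obtained are connected, so each lies in one cell of each partition. This proves (4).

(1). By (4), the projection of a union of cells is a union of cells. Common refinements give closure under boolean operations. Products with $\R$ are covered because the components of $G\times\R$ are the products of the components of $G$ with $\R$. Sets definable in $\rr^\circ$ clearly belong to $\rhat$.

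(2). Each component of a union of cells is a union of cells of the same partition. The relation in question is a union of components of $A\times A$.

(3). A subset of $\R$ in $\rhat$ without interior consists of one-point cells of some partition $\G$. These lie in $\bigcup_{G\in\G}(G\setminus\Int G)$, which is nowhere dense by~\ref{HWfact}.1. Now apply~\ref{miller}. As $\Q$ is not in $\rhat$, neither is $\N$.
\end{proof}

\emph{From now on, ``definable'' means definable in $\rhat$.} By (3), boundaries of definable sets are nowhere dense. Note also that (4) persists when the partition is refined.

\begin{blank}\label{small}
The image of a totally disconnected definable set under a definable map is totally disconnected.
\end{blank}

\begin{proof}
It is enough to show that the image of a definable $f\colon Z\to\R$ has no interior when $Z$ is totally disconnected. Apply~\ref{hat}.4 to $\{(f(z),z):z\in Z\}$. If $f(Z)$ has interior, then it meets a cell $W$ that is a nondegenerate interval. We obtain a continuous $s\colon W\to Z$ with $f(s(w))=w$ for all $w$. Then $s$ is not constant, which is impossible.
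\end{proof}

\begin{blank}\label{sheets}
Let $Y,A_1,\dots,A_k\subseteq\R^m\times\R$ be definable, and suppose that no fiber of $Y$ has interior. Take a partition as in~\ref{hat}.4 for these sets, and let $W$ be a nonempty connected subset of a cell.
\begin{enumerate}
\item Each component of $Y\cap(W\times\R)$ is the graph of a continuous function on $W$, and is contained in or disjoint from each $A_i$.
\item Fix $w_0\in W$, and let $f_y$ be the function in \textup{(1)} with $f_y(w_0)=y$. Then $(w,y)\mapsto f_y(w)$ is continuous on $W\times Y_{w_0}$.
\end{enumerate}
\end{blank}

\begin{proof}
Between two points of a fiber $Y_w$ there is a point outside $Y$, and through that point passes a continuous graph over $W$ that misses $Y$. Hence a component meets each fiber at most once. It also contains one of the graphs supplied by~\ref{hat}.4, so it equals that graph. This proves (1).

For (2), fix $(w,y)$ and $\epsilon>0$. There are continuous $p,q\colon W\to\R$ whose graphs miss $Y$ and such that
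\[
f_y(w)-\epsilon<p(w)<f_y(w)<q(w)<f_y(w)+\epsilon.
\]
By connectedness, $p<f_y<q$ on $W$, and likewise $p<f_{y'}<q$ on $W$ for all $y'\in Y_{w_0}$ with $p(w_0)<y'<q(w_0)$. Thus $|f_{y'}(w')-f_y(w)|<\epsilon$ for $(w',y')$ near $(w,y)$.
\end{proof}

\begin{blank}\label{closed}
If $\Gamma\subseteq\R^m\times\R^N$ is definable and has closed fibers, then there is a partition of $\R^m$ such that $\Gamma\cap(W\times\R^N)$ is closed in $W\times\R^N$ for every cell $W$.
\end{blank}

\begin{proof}
Apply~\ref{hat}.4 to the set of $(w,z,r)$ such that $r>0$ and the open ball of radius $r$ about $z$ misses $\Gamma_w$. If $w_0\in W$ and $z\notin\Gamma_{w_0}$, we obtain balls that miss $\Gamma_w$, vary continuously with $w\in W$, and are centered at $z$ when $w=w_0$. Their union is a neighborhood of $(w_0,z)$ in $W\times\R^N$.
\end{proof}

The following is the good directions lemma of o-minimality, with the usual proof.

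\begin{blank}\label{direction}
Let $X\subseteq\R^{n+1}$ be closed, nowhere dense and definable. Then the set $D$ of $v\in\R^n$ such that $X$ contains a segment parallel to $(v,1)$ is nowhere dense.
\end{blank}

\begin{proof}
If $n=0$, then $D$ is empty. Let $n>0$, and suppose that the definable set $D$ has interior. It is a projection of the closed definable set of all $(v,p,r)$ such that $r\geq1$ and $p+t(v,1)\in X$ for $0\leq t\leq1/r$. By~\ref{select}, we may take $p$ and $r$ to be $C^1$ functions of $v$ on a box. Write $p=(p',p'')\in\R^n\times\R$. The Jacobian determinant of $(v,t)\mapsto p(v)+t(v,1)$ is
\[
\det\bigl(tI+Dp'(v)-v\,Dp''(v)\bigr),
\]
a monic polynomial in $t$. It is therefore nonzero for some $t\in(0,1/r(v))$, so $X$ has interior, a contradiction.
\end{proof}

\section{Prelude to the proof of Theorem~A}\label{S:prelude}

This section is independent of $\rr$. Let $\K$ be a profinite complex in $\R^n$. We topologize $\K$ by the Hausdorff metric on vertex sets. Then $\K$ is compact and totally disconnected, and the face relation $\leq$ is closed.

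Let $T(\K)$ be the compact set of all tuples $(v_0,\dots,v_n)$ that list the vertices of a member of $\K$, with repetitions allowed. We call $\K$ definable if $T(\K)$ is, and similarly for families of complexes. An \textbf{isomorphism} of profinite complexes is a homeomorphism of their vertex sets that induces a bijection of their simplices.

\begin{dblank}\label{quotient}
Let $\Delta$ be the standard $n$-simplex. The map
\[
T(\K)\times\Delta\to|\K|,\qquad(v,\lambda)\mapsto\textstyle\sum_i\lambda_iv_i,
\]
is a continuous surjection of compact spaces. Its product with the identity of any metrizable space is therefore a closed map, and hence a quotient map. In particular, an isomorphism of profinite complexes extends to a homeomorphism of their supports that is affine on each simplex.
\end{dblank}

\begin{blank}\label{limits}
The following are equivalent for a compact metrizable space $X$.
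\begin{enumerate}
\item $X$ is a profinite polyhedron.
\item $X$ satisfies condition \textup{(3)} of Theorem~A$'$.
\item For some $N$, $X$ is homeomorphic to the support of a profinite complex with vertices in $\{(t,t^2,\dots,t^N):t\in K\}$.
\end{enumerate}
\end{blank}

\begin{proof}
Barycentric coordinates identify each point of a complex with a finitely supported probability measure on its vertices.

(1)$\Rightarrow$(2). Let $X=|\K|$. Choose finite decompositions $\mathcal P_j$ of $V(\K)$ into clopen sets, each refining the previous one, with diameters tending to $0$. Let $L_j$ be the abstract complex on $\mathcal P_j$ whose simplices are the images of the vertex sets of members of $\K$. Pushing measures forward gives a map $|\K|\to\varprojlim|L_j|$. It is continuous by~\ref{quotient}, and injective because $\mathcal P_j$ eventually separates any given finite set. It is surjective because $|\K|$ is compact and maps onto every $|L_j|$.

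(2)$\Rightarrow$(3). Let $X=\varprojlim|L_j|$ with $\dim L_j\leq d$, and let $V$ be the inverse limit of the vertex sets. Embed $V$ in $K$, and then in $\R^{2d+1}$ by $t\mapsto(t,\dots,t^{2d+1})$. The nonempty subsets of $V$ that project to a simplex of every $L_j$ have at most $d+1$ elements and form a compact family. Any $2d+2$ points of the curve are affinely independent, so the convex hulls of these subsets form a profinite complex $\K$.

As before, we have a continuous injection $|\K|\to X$. If $(x_j)\in X$, then the support of the measure $x_{j+1}$ maps onto that of $x_j$. These supports have bounded size, so the maps are eventually weight-preserving bijections. Hence $(x_j)$ comes from a point of $|\K|$.

(3)$\Rightarrow$(1) is trivial.
\end{proof}

\subsection*{Subdivision}
Ordinary barycenters are unsuitable here: when two vertices of a triangle merge, its barycenter does not tend to the midpoint of the limiting edge. For a nonempty finite $S\subseteq\I^n$, put instead
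\[
b(S)=\sum_{v\in S}\vol(P_v)\,v,
\]
where $P_v$ consists of the points of $\I^n$ that are at least as close to $v$, in the euclidean metric, as to any other point of $S$.

The weights are positive and sum to $1$. Since $b(S)$ is the integral over $\I^n$ of the nearest-point map to $S$, which is defined almost everywhere, dominated convergence shows that $b$ is continuous for the Hausdorff metric. On sets of bounded size, $b$ is semialgebraic, because the $P_v$ are polytopes with a bounded number of faces.

Assume for the rest of this section that $|\K|=\I^n$. For $\sigma\in\K$, let $b(\sigma)$ be the value of $b$ on the vertex set of $\sigma$. Then $b(\sigma)\in\sigma^\circ$, so $b$ embeds $\K$ in $\I^n$. Let $\sd\K$ consist of the simplices
\[
[b(\sigma_0),\dots,b(\sigma_l)],\qquad\sigma_0<\dots<\sigma_l\text{ in }\K.
\]
As in the finite case, their relative interiors are pairwise disjoint and cover $\I^n$, and that of the displayed simplex lies in $\sigma_l^\circ$. The weakly increasing chains of length $n+1$ form a compact space, so $\sd\K$ is a profinite complex.

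\subsection*{Sections}
Let $Y\subseteq\I^n\times\I$ be compact, with no fiber having interior. A \textbf{section} over $\sigma\in\K$ is a continuous function $\sigma\to\I$ whose graph lies in $Y$. Let $r_\sigma\colon\R^n\to\sigma$ be the nearest-point map. We give $C(\R^n)$ the topology of uniform convergence on compact sets.

\begin{blank}\label{ascoli}
\leavevmode
\begin{enumerate}
\item Every continuous function on $\sigma^\circ$ with graph in $Y$ extends to a section over $\sigma$.
\item The pairs $(\sigma,f\circ r_\sigma)$, where $f$ is a section over $\sigma\in\K$, form a compact subset of $\K\times C(\R^n)$.
\end{enumerate}
\end{blank}

\begin{proof}
For each $\epsilon>0$ there is $\delta>0$ such that a connected subset of $Y$ has diameter less than $\epsilon$ whenever its projection has diameter less than $\delta$. Otherwise, a Hausdorff limit of closures of counterexamples would be a nondegenerate continuum in one fiber. Applying this to graphs over segments, we see that all continuous functions with convex domain and graph in $Y$ have a common modulus of continuity. This gives (1).

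The maps $r_\sigma$ are $1$-Lipschitz and depend continuously on $\sigma$. By the Arzel\`a--Ascoli theorem, any sequence of pairs $(\sigma_j,F_j)$ as in (2) has a subsequence converging to some $(\sigma,F)$. We have $F_j=F_j\circ r_{\sigma_j}$ and $(r_{\sigma_j}(u),F_j(u))\in Y$ for all $u$, and both conditions pass to the limit.
\end{proof}

We say that $Y$ is \textbf{layered} over $\K$ if, for each $\sigma\in\K$, every component of $Y\cap(\sigma^\circ\times\I)$ is the graph of a continuous function on $\sigma^\circ$. We say that $Y$ is \textbf{full} if it contains $\I^n\times\{0,1\}$ and is a union of graphs of continuous functions on all of $\I^n$.

The next result is the heart of the induction.

\begin{proposition}\label{lift}
Suppose that $Y$ is full and layered over $\K$. Then there are a profinite complex $\LL=\LL(\K,Y)$ with support $\I^{n+1}$ and a homeomorphism $\Psi(u,y)=(u,\phi_u(y))$ of $\I^{n+1}$, with each $\phi_u$ increasing, such that $\Psi$ maps each open simplex of $\LL$ either into the complement of $Y$ or into a component of some $Y\cap(\sigma^\circ\times\I)$.
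\end{proposition}

\begin{proof}
Distinct sections over $\sigma$ differ at every point of $\sigma^\circ$, so the sections over $\sigma$ are linearly ordered. Call a pair of sections $f\leq g$ \textbf{tight} if $Y_u$ misses the open interval $(f(u),g(u))$ for all $u\in\sigma$. We allow $f=g$. By fullness, every point of $Y$ above $\sigma$ lies on a section, so tightness just means that no third section lies between $f$ and $g$. We need two facts.
\begin{itemize}
\item[(a)] The restriction of a tight pair to a face is tight.
\item[(b)] The triples $(\sigma,f\circ r_\sigma,g\circ r_\sigma)$, with $(f,g)$ tight over $\sigma$, form a compact space.
\end{itemize}
The first is immediate from the definition. For the second, by~\ref{ascoli} it suffices to show that a limit $(\sigma,f,g)$ of tight triples $(\sigma_j,f_j,g_j)$ is tight. If it is not, fullness gives a continuous $e\colon\I^n\to\I$ with graph in $Y$ and $f(u)<e(u)<g(u)$ for some $u\in\sigma$. Put $u_j=r_{\sigma_j}(u)$. Then $u_j\to u$, so $f_j(u_j)<e(u_j)<g_j(u_j)$ for large $j$, a contradiction.

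\subsubsection*{The complex}
Let $\LL$ consist of the convex hulls of the sets
\begin{equation}\tag{$*$}
\{(b_i,f(b_i)):0\leq i<j\}\cup\{(b_i,g(b_i)):j\leq i\leq l\}.
\end{equation}
Here $\sigma_0\leq\dots\leq\sigma_l$ is a weakly increasing chain in $\K$, $b_i=b(\sigma_i)$, the pair $(f,g)$ is tight over $\sigma_l$, and $0\leq j\leq l+1$.

The set $(*)$ projects onto the vertex set of a simplex of $\sd\K$, and at most one vertex has two preimages. Hence $(*)$ is affinely independent. By repeating or deleting entries of the chain, we may always take $l=n+1$, so (b) shows that the sets $(*)$ form a compact family. By (a), nonempty subsets of $(*)$ have the same form. Also,
\[
V(\LL)=\{(b(\sigma),y):\sigma\in\K,\ y\in Y_{b(\sigma)}\}
\]
is totally disconnected, because $b(\K)$ and the fibers of $Y$ are.

It remains to show that the open simplices of $\LL$ are pairwise disjoint and cover $\I^{n+1}$. Fix a strict chain $\sigma_0<\dots<\sigma_l=\sigma$, and let $\tau=[b_0,\dots,b_l]$ be the corresponding simplex of $\sd\K$. For $u=\sum\lambda_ib_i\in\tau^\circ$ and a section $f$ over $\sigma$, put
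\[
\bar f(u)=\sum_i\lambda_if(b_i).
\]
Since $b_l\in\sigma^\circ$ and $\lambda_l>0$, the map $f\mapsto\bar f(u)$ is strictly increasing. It is continuous on the compact space of sections over $\sigma$, and takes the values $0$ and $1$. Its image is therefore a compact subset of $\I$ whose complementary intervals in $\I$ are the $(\bar f(u),\bar g(u))$, for the tight pairs with $f\neq g$.

For a tight pair $(f,g)$ and $0\leq j\leq l+1$, put
\[
\psi_j(u)=\sum_{i<j}\lambda_if(b_i)+\sum_{i\geq j}\lambda_ig(b_i).
\]
Then $\bar f=\psi_{l+1}\leq\dots\leq\psi_0=\bar g$. Moreover, $\psi_{j+1}<\psi_j$ throughout $\tau^\circ$ if $f(b_j)<g(b_j)$, and $\psi_{j+1}=\psi_j$ otherwise. The open simplices of $\LL$ above $\tau^\circ$ are exactly the graphs of the $\psi_j$ and the nonempty regions $\{\psi_{j+1}<y<\psi_j\}$, as $(f,g)$ ranges over the tight pairs. (The regions come from the sets $(*)$ in which $b_j$ has two preimages.) By the previous paragraph, any two of these are equal or disjoint, and they cover $\tau^\circ\times\I$.

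\subsubsection*{The homeomorphism}
With $u\in\tau^\circ$ as above, the map $f\mapsto f(u)$ is also continuous and strictly increasing, and its image is $Y_u$. Hence $\bar f(u)\mapsto f(u)$ extends to an increasing homeomorphism $\phi_u$ of $\I$ that is affine on the complementary intervals. This defines a bijection $\Psi$. It sends the graph of $\bar f$ over $\tau^\circ$ into the graph of $f$, and it sends every other open simplex above $\tau^\circ$ into the complement of $Y$.

To prove continuity, take a weakly increasing chain $\sigma_0\leq\dots\leq\sigma_n$, a tight pair $(f,g)$ over $\sigma_n$, a point $\lambda\in\Delta$, and $t\in\I$. Put $u=\sum\lambda_ib(\sigma_i)$ and form the point
\[
\Bigl(u,\ \sum_i\lambda_i\bigl((1-t)f+tg\bigr)(b(\sigma_i)),\ (1-t)f(u)+tg(u)\Bigr).
\]
It lies on the graph of $(u,y)\mapsto\phi_u(y)$, as one sees by applying (a) to the largest $\sigma_i$ with $\lambda_i>0$. Conversely, every point of that graph has this form. By (b), the data range over a compact space, so the graph is compact. Thus $\Psi$ is a continuous bijection of $\I^{n+1}$, hence a homeomorphism.
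\end{proof}

\section{Families and the proofs of the theorems}\label{S:proofs}

Recall that $\rr$ does not define $\N$ and that definability refers to $\rhat$. Theorem~A will follow from a version with parameters.

\begin{thmd}
Let $A_1,\dots,A_k\subseteq\R^m\times\R^n$ be definable, with bounded fibers over $\R^m$. Then there are definable families $(h_w)_{w\in\R^m}$ of homeomorphisms of $\R^n$ and $(\K_w)_{w\in\R^m}$ of profinite complexes with support $\I^n$ such that each $h_w((A_i)_w)$ is a union of open simplices of $\K_w$.
\end{thmd}

\subsection*{Proof of Theorem~D}
We use induction on $n$, the case $n=0$ being trivial. Assume the result for $n$, and consider sets in $\R^m\times\R^{n+1}$. We omit $w$ from the notation, with the understanding that everything said to be definable is so uniformly in $w$. We may replace the $A_i$ by their images under a definable homeomorphism of $\R^{n+1}$.

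The inductive hypothesis will be used twice, in the following form.

\begin{itemize}
\item[$(\dagger)$] Let $Z\subseteq\R^n\times\R$ be definable with no fiber having interior, and let $B\subseteq\R^n$ be bounded and definable. After changing the first $n$ coordinates by a definable homeomorphism, there is a definable profinite complex $\K$ with support $\I^n$ such that $B$ is a union of open simplices and the following holds. For $\sigma^\circ\subseteq B$, each component of $Z\cap(\sigma^\circ\times\R)$ is the graph of a continuous function on $\sigma^\circ$, and is contained in or disjoint from each $A_i$. These components form a definable family.
\end{itemize}

To prove $(\dagger)$, restore $w$ and take a partition $\G$ of $\R^m\times\R^n$ as in~\ref{sheets} for $Z,A_1,\dots,A_k$. Apply the inductive hypothesis to the sets $G\cap B$ with $G\in\G$. If $\sigma^\circ\subseteq h_w(B_w)$, then $W=\{w\}\times h_w^{-1}(\sigma^\circ)$ is a connected subset of some $G\in\G$, so~\ref{sheets}.1 applies to $W$. It also applies to the cell containing $W$. Hence two points of $Z\cap(W\times\R)$ lie in the same component of that set if and only if they lie in the same component of $Z\cap(G\times\R)$. There are finitely many $G$, so definability follows from~\ref{hat}.2.

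\subsubsection*{Step 1: removing vertical segments}
Let $X$ be the union of the boundaries of the $A_i$. It is compact and nowhere dense. Let $D$ be as in~\ref{direction}, and choose $v\notin D$ definably: take the lexicographically least point of $\I^n$ at maximal distance from $D$, or $v=0$ if $D$ is empty. After the shear $(u,y)\mapsto(u-yv,y)$, no fiber $X_u$ has interior.

After a definable affine change of the last coordinate, we have $X\subseteq\R^n\times(0,1)$. Let $\pi$ be the projection on $\R^n$. As the $A_i$ are bounded, they lie in $\pi(X)\times(0,1)$.

\subsubsection*{Step 2: enlarging $X$ to a full set}
Apply $(\dagger)$ with $Z=X$ and $B=\pi(X)$. Now $X\subseteq\I^n\times\I$ is layered over a definable complex $\K'$. By~\ref{ascoli}.1, the sections of $X$ are the closures of the components in $(\dagger)$. They therefore form a definable family that covers $X$. A section over $\sigma$ is determined by its value at $b(\sigma)$, so this family is indexed by the totally disconnected definable set of pairs $(v,y)$, where $v\in T(\K')$ lists the vertices of some $\sigma$ and $y\in X_{b(\sigma)}$.

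Put $\chi(u)=\max(0,1-\dist(u,\I^n))$. Let $Y\subseteq\R^n\times\I$ be the union of $\R^n\times\{0,1\}$ and the graphs of all the functions
\[
\chi\cdot(f\circ r_\sigma),\qquad\sigma\in\K',\quad f\text{ a section of $X$ over }\sigma.
\]
Then $Y$ is definable and contains $X$. It is a union of graphs of continuous functions on $\R^n$, and it is closed by~\ref{ascoli}.2. By~\ref{small}, no fiber of $Y$ has interior. Outside $[-1,2]^n$, its fibers equal $\{0,1\}$.

\subsubsection*{Step 3: lifting}
Apply $(\dagger)$ again, with $Z=Y$ and $B=[-1,2]^n$, to obtain a complex $\K$. In the new coordinates, $B\subseteq\I^n$, so the $A_i$ lie in $\I^{n+1}$. Replace $Y$ by $Y\cap\I^{n+1}$. This set is compact and full, and it contains the boundaries of the $A_i$. It is layered over $\K$, and each component above an open simplex is contained in or disjoint from each $A_i$. (Above an open simplex that misses $B$, the components are the graphs of $0$ and $1$, which miss the $A_i$.)

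Take $\LL=\LL(\K,Y)$ and $\Psi$ from~\ref{lift}. The image under $\Psi$ of an open simplex either lies in one of these components, or is a connected set that misses the boundary of every $A_i$. In both cases it is contained in or disjoint from each $A_i$. Thus each $\Psi^{-1}(A_i)$ is a union of open simplices of $\LL$.

The sections of $Y$ form a definable family by $(\dagger)$, and $b$ is semialgebraic. Hence the formulas in the proof of~\ref{lift} show that $\LL$ and $\Psi$ are definable. Finally, extend each $\phi_u$ by the identity outside $\I$, and extend $\Psi$ to $\R^{n+1}$ by $(u,y)\mapsto(u,\phi_{r(u)}(y))$, where $r$ is the nearest-point map to $\I^n$. This is a definable homeomorphism. \qed

\subsection*{Proof of Theorem~A}
Take $m=0$ in Theorem~D. By~\ref{small}, the set of coordinates of vertices has no interior. The last assertion now follows from~\ref{hat}.3. \qed

\medskip
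Let $\mathfrak U$ be the structure $\rhat$ for $\rr=(\rbar,K)$, with $K$ as in~\ref{cantor}. By~\ref{hat}, it does not define $\N$, and it defines every subset of each totally disconnected set that it defines.

\subsection*{Proof of Theorem~A$'$}
Let $E$ be compact and tame, and apply Theorem~A in $(\rbar,E)$. The simplices of $\K$ contained in the closed set $h(E)$ form a closed subfamily of $\K$. This subfamily is a profinite complex with support $h(E)$, which proves (1)$\Rightarrow$(2).

By~\ref{limits}, conditions (2) and (3) are equivalent, and they imply that $X$ is homeomorphic to some $|\K|$ with vertices in $\{(t,\dots,t^N):t\in K\}$. Then $T(\K)$ is definable in $\mathfrak U$, hence so is $|\K|$. This gives (1). \qed

\subsection*{Proof of Theorem~B}
Let $V_0=\R^0$ and
\[
V_{n+1}=\{b(S):S\subseteq V_n,\ 1\leq\#S\leq n+1\}\times K.
\]
By induction, these sets are compact and definable in $\mathfrak U$, and they are totally disconnected by~\ref{small}. Every subset of a power of $V_n$ is then definable in $\mathfrak U$, which proves (1).

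For (2), we show that each complex produced by the proof of Theorem~D is isomorphic to one with support $\I^n$ and vertices in $V_n$. This suffices: by~\ref{quotient} the isomorphism extends to a homeomorphism of $\I^n$, which preserves the boundary and so extends radially to $\R^n$.

The case $n=0$ is trivial. A complex produced in dimension $n+1$ has the form $\LL(\K,Y)$, where $\K$ was produced in dimension $n$. By induction, there is an isomorphism $\sigma\mapsto\sigma^*$ from $\K$ to a complex $\K^*$ with support $\I^n$ and vertices in $V_n$. Then $b(\sigma)\mapsto b(\sigma^*)$ is an isomorphism $\sd\K\to\sd\K^*$. It extends to a homeomorphism $\theta$ of $\I^n$ that maps each $\sigma^\circ$ onto $(\sigma^*)^\circ$.

The last coordinates of the vertices of $\LL(\K,Y)$ form a compact set $C\subseteq\I$, which has no interior by~\ref{small}. Hence $C$ lies in a Cantor subset of $\I$ containing $0$ and $1$, so there is an increasing homeomorphism $\rho$ of $\I$ with $\rho(C)\subseteq K$.

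The set $Y^*=(\theta\times\rho)(Y)$ satisfies the hypotheses of~\ref{lift} over $\K^*$. The map $\theta\times\rho$ carries sections to sections and tight pairs to tight pairs, and thus carries the sets $(*)$ for $(\K,Y)$ onto those for $(\K^*,Y^*)$. It therefore restricts to an isomorphism $\LL(\K,Y)\to\LL(\K^*,Y^*)$. The vertices of the latter complex lie in $V_{n+1}$. \qed

\subsection*{Proof of Theorem~C}
Identify $\R^n$ semialgebraically with the interior of $Q=[-1,1]^n$. Add $\R^m\times Q$ and $\R^m\times\Int Q$ to the list of the $A_i$. It suffices to find a trivialization of $W\times Q$ that respects all of these sets.

Take $(h_w)$ and $(\K_w)$ from Theorem~D, and consider the following definable families.
\begin{itemize}
\item $C_w\subseteq\R$ is the set of coordinates of vertices of $\K_w$. It has no interior, by~\ref{small}.
\item $T_w=T(\K_w)$.
\item $T_{i,w}\subseteq T_w$ consists of the tuples whose open simplex lies in $h_w((A_i)_w)$.
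\item $\Gamma_w\subseteq Q\times\I^n$ is the graph of the restriction of $h_w$ to $Q$.
\end{itemize}
Choose a partition of $\R^m$ that satisfies~\ref{hat}.4 for $C$, $T$ and the $T_i$, and satisfies~\ref{closed} for $\Gamma$. Fix a cell $W$ and $w_0\in W$.

By~\ref{sheets}, following the components of $C\cap(W\times\R)$ gives bijections $\theta_w\colon C_{w_0}\to C_w$ that are jointly continuous in $w$ and the argument. They are definable by~\ref{hat}.2. Every point of $T$ or $T_i$ above $W$ lies on a continuous graph over $W$ contained in that set, and each coordinate of such a graph follows a component of $C\cap(W\times\R)$. Hence $\theta_w$, applied to each coordinate, maps $T_{w_0}$ onto $T_w$ and $T_{i,w_0}$ onto $T_{i,w}$.

We thus have isomorphisms $\K_{w_0}\to\K_w$. Their affine extensions $\Theta_w\colon\I^n\to\I^n$ carry $h_{w_0}((A_i)_{w_0})$ onto $h_w((A_i)_w)$, and $(w,u)\mapsto\Theta_w(u)$ is continuous by~\ref{quotient}. The map $(w,x)\mapsto h_w(x)$ is continuous on $W\times Q$, because it has closed graph and takes values in $\I^n$.

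Since $Q$ and $\I^n$ are compact, the continuous injections $(w,x)\mapsto(w,h_w(x))$ and $(w,u)\mapsto(w,\Theta_w(u))$ are closed maps, hence embeddings. Therefore
\[
(w,x)\mapsto\bigl(w,\ h_w^{-1}\Theta_wh_{w_0}(x)\bigr)
\]
is the required homeomorphism of $W\times Q$. \qed

\section{Concluding remarks}\label{S:conc}

\begin{dblank}
Theorem~A$'$ separates sets that have the same dimensions and very similar cells. Given $q_j\in(0,1]$ for $j\geq1$, consider the comb
\[
E=(\I\times\{0\})\cup(\{0\}\times\I)\cup\bigcup_{j\geq1}\bigl(\{2^{-j}\}\times[0,q_j]\bigr).
\]
It is a countable union of segments, and its topological and Assouad dimensions are $1$. If all $q_j=1$, then $E$ is the support of a profinite complex. If the $q_j$ are dense in $\I$, then no set homeomorphic to $E$ is tame. Indeed, the tip of a tooth is interior to no arc in $E$, so it is a vertex of every triangulation. The vertex set is closed and would therefore contain the segment $\{0\}\times\I$.
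\end{dblank}

\begin{dblank}
The one-point compactification of an infinite, countable, locally finite complex of finite dimension satisfies condition (3) of Theorem~A$'$: at stage $j$, identify all but the first $j$ vertices. A closed connected topological $4$-manifold is smoothable off a point~\cite[\S8.2]{FQ}, so it is such a compactification. Hence every closed connected $4$-manifold has a tame embedding. This includes those that are not polyhedra, which have no embedding definable in an o-minimal structure.
\end{dblank}

\begin{dblank}
The open core cannot be replaced by $\rr$ in Theorem~A. The set of real algebraic numbers is tame~\cite{densepairs}, but in a profinite complex on the line, every union of open simplices has interior or is nowhere dense.
\end{dblank}

\subsection*{Open issues and further directions}
We have not shown that $h$ and $\K$ can be defined in $\rr$ itself. The larger structure $\rhat$ is used to follow a component from one fiber to another, and it is noted in~\cite{HW} that such components need not be definable. Can this be circumvented?

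Can a continuous definable real function on a compact set always be made affine on the simplices of a triangulation? This is true in o-minimal structures, but the change of coordinates in Step~1 need not respect the function.

Is every compact topological manifold a profinite polyhedron? By Theorem~A$'$, this is the same as asking whether each of them can be embedded in a euclidean space without defining $\N$.

\end{document}
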